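\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{assumption}{Assumption}

\begin{document}

\title[Branching diffusions and the stochastic porous medium equation]{Interacting branching diffusions and the porous medium equation with space-time white noise}
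\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the porous medium equation with branching noise, $du=\partial_x^2u^m\,dt+\sqrt u\,dW$, on the real line. We prove that its martingale problem is well posed for every $m>1$ and every finite initial measure. For $m=2$ we show that it is the scaling limit of critical branching Brownian motions with a short-range repulsion. As a consequence, the descendants of one particle, conditioned to survive until time $t$, spread on the scale $t^{2/3}$ and converge to a universal random profile. We also prove finite speed of propagation for non-negative solutions under space-time white noise of arbitrary intensity, with a bound that does not depend on the noise.
\end{abstract}

\maketitle

\section{Introduction}

We consider non-negative solutions of the stochastic porous medium equation
\begin{equation}\label{spme}
du=\partial_x^2\alpha(u)\,dt+\sigma\,dW\qquad\text{in }(0,\infty)\times\R,
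\end{equation}
where $W$ is space-time white noise and $\alpha$ is non-decreasing. The model case is $\alpha(u)=u^m$, $m>1$, with the branching noise
\begin{equation}\label{br}
\sigma=\sqrt{u\,c(u)}.
\end{equation}

This equation is expected to describe a large population whose members avoid crowding and reproduce critically at rate $c$. The simplest microscopic model consists of particles that move according to
\begin{equation}\label{fixed}
dY^i=-\sum_jV'(Y^i-Y^j)\,dt+\sqrt2\,dB^i,
\end{equation}
with a short-range repulsive potential $V$ of integral one. At rate one, each particle either dies or splits in two, with equal probabilities. Dareiotis, Gerencs\'er and Gess \cite[Section 1.1]{DGG}, building on \cite{MR}, gave a formal argument (without the Brownian term) that the measures $N^{-1}\sum_i\delta_{N^{-2/3}Y^i(Nt)}$ should converge to a solution of
\begin{equation}\label{limit}
du=\tfrac12\partial_x^2u^2\,dt+\sqrt u\,dW .
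\end{equation}

The same model is one of the motivating examples in the numerical work of Ba\v nas, Gess and Vieth \cite{BGV}. Their convergence theory rests on monotonicity in $H^{-1}$, and it reaches this example for $c(u)=u$ and spatially regular noise. Multiplicative white noise enters only in a simulation, which suggests that the support still spreads at finite speed. This leaves three basic questions. Does \eqref{limit} determine the law of $u$? Is it the limit of the particle system? Does it have a free boundary? We answer all three affirmatively.

\begin{enumerate}[i)]
\item \emph{Well-posedness.} For constant $c$ and any continuous non-decreasing $\alpha$, solutions of \eqref{spme}--\eqref{br} are unique in law, and the $1$-Wasserstein distance contracts in the mean (Theorem~\ref{thm_unique}). For $\alpha(u)=u^m$, $m>1$, a solution exists for every finite initial measure and is the limit of an implementable lattice scheme (Theorem~\ref{thm_conv}).
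\item \emph{Derivation from particles.} If $V$ is smooth, repulsive and positive definite, the rescaled system \eqref{fixed} converges to \eqref{limit} (Theorem~\ref{thm_conv}). No preparation of the initial data is needed. The Brownian term disappears in the limit, but the result is false without it (Remark~\ref{rem_noBM}).
\item \emph{Finite speed of propagation.} For $\alpha(u)=u^m$ and any square integrable intensity $\sigma$, the probability that the support advances by more than $R$ within time $T$ is at most $C_m|\mu_0|(T/R^{m+1})^{1/(m-1)}$, where $|\mu_0|$ is the initial mass (Theorem~\ref{thm_fsp}).
\item \emph{A random analogue of the Barenblatt profile.} Start \eqref{fixed} from one particle and condition on survival until time $t$. Then $t^{-1}\sum_i\delta_{t^{-2/3}Y^i(t)}$ converges in law to a compactly supported random density whose law does not depend on $V$ (Theorem~\ref{thm_yaglom}). Without the repulsion the scale would be $t^{1/2}$.
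\end{enumerate}
For density-dependent rates $c$ we prove that every limit point of the particle systems solves \eqref{spme}--\eqref{br}. We do not prove uniqueness in that case, and we obtain no rates of convergence.

The obstacle to uniqueness is that $\sqrt u$ is most singular exactly where the diffusion degenerates. We couple two solutions through a noise that is indexed by mass rather than by position. Their distribution functions then solve a stochastic $p$-Laplace equation, to which the Yamada--Watanabe argument applies.

The obstacle to the particle limit is that branching injects energy at a rate inversely proportional to the interaction range $\eps$. The estimates that give compactness without branching therefore diverge. We use the divergent energy bound only on scales slightly above $\eps$, where it still identifies the local pressure. The gap to macroscopic scales is closed by an $H^{-1}$ estimate. Since the pressure is identified only in $L^1$, this estimate has to be truncated, which is possible because the microscopic pressure is non-negative.

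Section~\ref{sec_not} contains the notion of solution and an energy inequality. Uniqueness is proved in Section~\ref{sec_unique}. In Section~\ref{sec_part} we introduce the two particle approximations and derive a priori estimates, and in Section~\ref{sec_conv} we pass to the limit. Sections~\ref{sec_fsp} and~\ref{sec_yaglom} treat the propagation of the support and the descendants of a single particle.

\subsection*{Comments on the literature}
The closest earlier work is \cite{DGG}. It constructs martingale solutions on an interval for a large class of continuous coefficients, and proves uniqueness when $\sigma$ behaves like $u^{(m+1)/2}$ near zero. This excludes $\sqrt u$. For linear $\alpha$ and constant $c$, the solution is the density of super-Brownian motion \cite{KS}. Its law is identified by the branching property, which is lost for nonlinear $\alpha$. Recent results for linear diffusion include \cite{Han,LXY}. According to the preprint \cite{nonuniq}, pathwise uniqueness fails already for super-Brownian motion, so uniqueness in law is the natural goal.

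Writing branching noise in the mass coordinate is an idea of Dawson and Li \cite{DL} and Xiong \cite{X}; see also \cite{HLY}. What we add in Section~\ref{sec_unique} is that it is compatible with an arbitrary monotone diffusion, in a class of solutions with no assumed regularity.

For a fixed interaction range, the particle limit is a nonlocal superprocess \cite{MR}. Local limits without branching noise go back to Oelschl\"ager \cite{O85,O90} and to Lions and Mas-Gallic \cite{LMG}, and our first energy estimate is of Oelschl\"ager's type. Models with births and deaths are treated in \cite{EKLRT}, where the local limits are deterministic. The division into a small-scale and a large-scale replacement follows \cite{GPV}. We know of no earlier derivation of a degenerate diffusion equation with branching noise from particles.

Finite speed of propagation is known for spatially regular noise \cite{BR,G,FG,GSU}. Our iteration over shrinking regions is in the spirit of \cite{FG}. The quadratic variation of a non-negative mass was used to prove compact support for the stochastic heat equation in \cite{Kr}. There the noise must be strong enough, whereas here it is arbitrary.

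\section{Notation and preliminaries}\label{sec_not}

Let $\M$ be the space of finite non-negative measures on $\R$ with the weak topology. We write $\mu(\phi)=\int\phi\,d\mu$ and $|\mu|=\mu(\R)$, and we identify a density with its measure. The topology is induced by
\[
d(\mu,\mu')=\sup\{\mu(\phi)-\mu'(\phi):\ \|\phi\|_\infty\le1,\ \mathrm{Lip}(\phi)\le1\}.
\]
The distribution function of $\mu_t$ is $F_t(x)=\mu_t((-\infty,x])$. If $\|F-F'\|_1<\infty$, then $|\mu|=|\mu'|$ and $d(\mu,\mu')\le\|F-F'\|_1$. Here $\|\cdot\|_p$ is the norm of $L^p(\R)$, and $(\cdot,\cdot)$ is the scalar product of $L^2(\R)$.

For a kernel $Q$ we put $Q_\eps=\eps^{-1}Q(\cdot/\eps)$ and $\hat Q(\xi)=\int e^{-i\xi x}Q\,dx$. We write $f^\delta=\eta_\delta*f$, where $\eta\in C_c^\infty$ is an even probability density. The kernel $g(x)=\frac12e^{-|x|}$ satisfies $\lambda^2g_\lambda''=g_\lambda-\delta_0$.

\begin{definition}\label{def_sol}
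Let $\alpha:[0,\infty)\to[0,\infty)$ be continuous and non-decreasing with $\alpha(0)=0$, and let $\mu_0\in\M$. A \textbf{solution} of \eqref{spme} consists of a filtered probability space, a continuous adapted $\M$-valued process $\mu$ starting at $\mu_0$, and progressively measurable fields $u\ge0$ and $\sigma$ with the following properties.
\begin{enumerate}[i)]
\item Almost surely, $\mu_t=u(t,\cdot)$ for a.e.\ $t$, and $\alpha(u),\sigma^2\in L^1((0,T)\times\R)$ for all $T$.
\item For every $\phi\in C_c^\infty(\R)$, the process
\[
M_t(\phi)=\mu_t(\phi)-\mu_0(\phi)-\int_0^t(\alpha(u),\phi'')\,ds
\]
is a continuous local martingale with $\langle M(\phi)\rangle_t=\int_0^t(\sigma^2,\phi^2)\,ds$.
\end{enumerate}
If $\sigma^2=u\,c(u)$, we speak of a solution of \eqref{spme}--\eqref{br}.
\end{definition}

By approximation, ii) holds for all $\phi\in C_b^2(\R)$, and $M$ extends to an orthogonal martingale measure \cite{W}. We call a bounded stopping time $\tau$ \emph{localizing} if
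\[
\sup_{t\le\tau}|\mu_t|+\int_0^\tau\!\!\int(\alpha(u)+\sigma^2)\,dx\,dt
\]
is bounded by a constant. There are localizing times that increase to infinity. A \emph{weight} is a non-negative, integrable, Lipschitz function on $\R$.

Let $\psi^\delta_x(y)=\int_y^\infty\eta_\delta(x-z)\,dz$. Then $F_t^\delta(x)=\mu_t(\psi^\delta_x)$, and hence
\[
dF^\delta_t(x)=\partial_x\alpha(u)^\delta(x)\,dt+dM_t(\psi_x^\delta).
\]
Consider two solutions on the same filtered space, and put $Z=F-F'$. Let $\beta\in C^2(\R)$, let $\omega$ be a weight, and let $\tau$ be localizing for both solutions. We apply It\^o's formula for each $x$, take expectations, and integrate by parts in $x$. This gives
\begin{align}
\E\int\omega\beta(Z^\delta_\tau)\,dx&=\int\omega\beta(Z_0^\delta)\,dx+\frac12\E\int\omega\int_0^\tau\beta''(Z^\delta)\,d\langle Z^\delta(x)\rangle_t\,dx\nonumber\\
&\quad-\E\int_0^\tau\!\!\int\big(\alpha(u)-\alpha(u')\big)^\delta\Big[\omega\beta''(Z^\delta)(u-u')^\delta+\omega'\beta'(Z^\delta)\Big]dx\,dt.\label{ito}
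\end{align}

The next lemma shows that every solution has locally finite energy.

\begin{lemma}\label{lem_energy}
For every solution, every weight $\omega$ and every localizing time $\tau$,
\[
2\E\int_0^\tau\!\!\int\omega\,u\,\alpha(u)\le\int\omega F_0^2-2\E\int_0^\tau\!\!\int\omega'F\alpha(u)+\E\int_0^\tau\!\!\int\omega(x)\int_{-\infty}^x\sigma^2\,dy\,dx\,dt<\infty .
\]
\end{lemma}

\begin{proof}
Take $\mu'=0$ and $\beta(z)=z^2$ in \eqref{ito}, drop the left-hand side, and let $\delta\to0$. Fatou's lemma applies to $\omega\,\alpha(u)^\delta u^\delta\ge0$. The other terms converge, since $\alpha(u)^\delta\to\alpha(u)$ in $L^1$, while $F^\delta\to F$ and $\psi_x^\delta\to\one_{(-\infty,x)}$ boundedly and almost everywhere.
\end{proof}

\section{Uniqueness in law}\label{sec_unique}

In this section $c$ is a positive constant. After a linear time change we may assume $c=1$. We first express the noise in the mass coordinate. Let $F_s^{-1}(a)=\inf\{x:F_s(x)>a\}$.

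\begin{lemma}\label{lem_rep}
Let $\mu$ be a solution with $\sigma^2=u$. On an extension of the probability space there is a cylindrical Wiener process $\cB$ on $L^2(0,\infty)$ such that
\begin{equation}\label{rep}
M_t(\psi)=\int_0^t\!\!\int_0^{|\mu_s|}\psi(F_s^{-1}(a))\,\cB(ds,da)\qquad\text{for all }\psi\in C_b^2(\R).
\end{equation}
\end{lemma}

\begin{proof}
For a.e.\ $s$ the measure $\mu_s$ has no atoms. Hence $F_s$ maps $\mu_s$ to Lebesgue measure on $(0,|\mu_s|)$, and $F_s^{-1}(F_s(y))=y$ for $\mu_s$-a.e.\ $y$. With an independent cylindrical Wiener process $\tilde\cB$, set
\[
\cB_t(h)=\int_0^t\!\!\int_\R h(F_s(y))\,M(ds,dy)+\int_0^t\!\!\int_{|\mu_s|}^\infty h(a)\,\tilde\cB(ds,da).
\]
By the first property, $\cB(h)$ is a continuous local martingale with quadratic variation $t\|h\|_2^2$. By L\'evy's theorem, $\cB$ is a cylindrical Wiener process. The defining identity extends to predictable integrands. For $h=\psi(F_s^{-1}(\cdot))\one_{(0,|\mu_s|)}$, the second property gives \eqref{rep}.
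\end{proof}

\begin{theorem}[Uniqueness and contraction]\label{thm_unique}
Let $\alpha$ be as in Definition~\ref{def_sol} and let $c$ be constant. Any two solutions of \eqref{spme}--\eqref{br} can be realized on one probability space in such a way that
\begin{equation}\label{contr}
\E\|F_t-F_t'\|_1\le\|F_0-F_0'\|_1\qquad\text{for all }t\ge0 .
\end{equation}
In particular, the law of a solution is determined by $\mu_0$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem_rep} to both solutions. We then use the Yamada--Watanabe construction, which takes $\mu$ and $\mu'$ conditionally independent given the driving noise; see \cite{Ku}. It yields one filtered space on which both satisfy \eqref{rep} with the same cylindrical Wiener process $\cB$. By \eqref{rep}, both are solutions on this space.

For $\psi=\psi_x^\delta$, the integrand in \eqref{rep}, extended by zero, equals $\int\eta_\delta(x-z)\one_{\{a<F_s(z)\}}dz$. By Jensen's inequality, $Z=F-F'$ therefore satisfies
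\begin{equation}\label{qv}
\frac{d}{dt}\langle Z^\delta(x)\rangle_t\le\int\eta_\delta(x-z)\int_0^\infty\big|\one_{\{a<F_t(z)\}}-\one_{\{a<F'_t(z)\}}\big|\,da\,dz=|Z_t|^\delta(x).
\end{equation}
Let $\beta_n\in C^2(\R)$ be the Yamada--Watanabe approximations of the modulus. They are convex and satisfy
\[
0\le\beta_n(z)\uparrow|z|,\qquad|\beta_n'|\le1,\qquad|z|\beta_n''(z)\le2/n .
\]
We use \eqref{ito} with $\beta=\beta_n$, a compactly supported weight $\omega\le1$, and $t\wedge\tau$ in place of $\tau$.

To let $\delta\to0$, note that $\alpha(a)b\le a\alpha(a)+b\alpha(b)$ for $a,b\ge0$, by monotonicity. Integrating against $\eta_\delta\otimes\eta_\delta$ gives
\[
\big|(\alpha(u)-\alpha(u'))^\delta(u-u')^\delta\big|\le4\big(u\alpha(u)+u'\alpha(u')\big)^\delta .
\]
By Lemma~\ref{lem_energy}, the right-hand side converges in $L^1$ on $\{s\le\tau\}\times\supp\omega$. So the corresponding term of \eqref{ito} converges, and its limit has the favourable sign because $(\alpha(u)-\alpha(u'))(u-u')\ge0$. Together with \eqref{qv} we obtain
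\[
\E\int\omega\beta_n(Z_{t\wedge\tau})\le\|Z_0\|_1+\frac tn\|\omega\|_1+\|\omega'\|_\infty\,\E\int_0^\tau\!\!\int\big(\alpha(u)+\alpha(u')\big).
\]
First let $n\to\infty$, then let $\omega\uparrow1$ with $\|\omega'\|_\infty\to0$, and finally let $\tau\uparrow\infty$. Fatou's lemma gives \eqref{contr}. If $\mu_0=\mu_0'$, the two continuous processes are indistinguishable.
\end{proof}

\section{Particle approximations}\label{sec_part}

\subsection{The two systems}
From now on $c:[0,\infty)\to[0,\infty)$ is bounded and Lipschitz, and $N\to\infty$ is a real parameter. Each particle carries mass $1/N$, and $\mu^N_t$ is the resulting measure. The initial configuration is finite and deterministic. At rate $Nc^N_t(x)$, a particle at $x$ is replaced by zero or two particles at $x$, with equal probabilities.

\emph{System (D): interacting branching diffusions.} Between branching events,
\[
dX^i=-\big((V_\eps)'*\mu_t^N\big)(X^i)\,dt+\sqrt{2\nu_N}\,dB^i,\qquad c_t^N=c(V_\eps*\mu_t^N).
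\]
For this system we set $m=2$ and $\alpha(z)=\nu z+z^2/2$.

\begin{assumption}\label{assD}
\begin{enumerate}[i)]
\item $V\in C_c^\infty(\R)$ is even and non-increasing on $[0,\infty)$, with $\int V=1$ and $\hat V\ge0$.
\item The parameters $\eps=\eps_N>0$ and $\nu_N>0$ satisfy
\[
\nu_N\to\nu\in[0,\infty),\qquad N\eps\to\infty,\qquad\eps/\nu_N\to0 .
\]
\end{enumerate}
\end{assumption}

\begin{example}\label{ex_scaling}
Part i) holds for $V=\rho*\rho$, where $\rho\in C_c^\infty$ is an even unimodal probability density. If $Y^i$ is the system \eqref{fixed}, then $X^i(t)=N^{-2/3}Y^i(Nt)$ is system (D) with $c=1$, $\eps=N^{-2/3}$ and $\nu_N=N^{-1/3}$. Part ii) then holds with $\nu=0$.
\end{example}

\emph{System (L): a lattice scheme.} Let $m>1$ and $\alpha(z)=z^m$, and let $h=h_N\to0$ with $Nh\to\infty$. The particles live on $h\mathbb Z$. Put $w_j=\mu^N_t(\{jh\})/h$. A particle at $jh$ jumps to each neighbouring site at rate $h^{-2}w_j^{m-1}$, and $c^N_t(jh)=c(w_j)$.

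Both systems are conservation laws with a non-negative pressure $\Gamma^N$. For (D), let $K(x)=-xV'(x)$, which is a probability density. We set $\Gamma^N=\Pi+\nu_N\mu^N$, where
\[
\Pi(\psi)=\frac12\iint K_\eps(x-y)\int_0^1\psi(x+r(y-x))\,dr\,\mu^N(dx)\mu^N(dy).
\]
Symmetrization in $x$ and $y$ shows that $\Pi(\phi'')=-\mu^N\big(\phi'\,(V_\eps)'*\mu^N\big)$. For (L), we set $\Gamma^N=\sum_jw_j^m(1-|x-jh|/h)_+\,dx$.

In both cases It\^o's formula shows that, for $\phi\in C_b^2$,
\begin{equation}\label{mart}
M^N_t(\phi)=\mu^N_t(\phi)-\mu^N_0(\phi)-\int_0^t\Gamma^N_s(\phi'')\,ds
\end{equation}
is a local martingale with jumps of size at most $2\|\phi\|_\infty/N$, and that
\begin{equation}\label{bracket}
0\le\frac d{dt}\langle M^N(\phi)\rangle_t-\mu^N_t(c_t^N\phi^2)\le\frac2N\|\phi'\|_\infty^2|\Gamma^N_t| .
\end{equation}
The total mass is a martingale.

We fix $T>0$ and $A\ge|\mu_0^N|$, drop the superscript $N$, and put
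\[
\tau_A=\inf\{t:|\mu_t|\ge A\},\qquad\tau=\tau_A\wedge T,\qquad\E_\tau[f]=\E\int_0^\tau f_t\,dt .
\]
Then $\PP(\tau_A<\infty)\le|\mu_0|/A$ and $\E_\tau[|\mu|]\le T|\mu_0|$. Constants $C$ may depend on $A$, $T$ and the data of the model. They do not depend on $N$, on $\lambda$, or on the initial configuration.

The aim of this section is to replace the microscopic pressure and branching rate by functions of the macroscopic average $u^\lambda=g_\lambda*\mu$, $0<\lambda\le1$.

\begin{proposition}\label{prop_repl}
For system (L), and for system (D) under Assumption~\ref{assD},
\begin{gather}
\limsup_{N\to\infty}\E_\tau\big[\|u^\lambda\|_{m+1}^{m+1}\big]\le C,\label{H1}\\
\lim_{\lambda\to0}\limsup_{N\to\infty}\E_\tau\Big[d\big(\Gamma,\alpha(u^\lambda)\big)+\mu\big(|c^N-c(u^\lambda)|\big)\Big]=0.\label{H2}
\end{gather}
\end{proposition}

\subsection{A priori estimates for the diffusions}
For an even function $k\in C_b^2$, let $H_k=\iint k(x-y)\mu(dx)\mu(dy)$. By It\^o's formula, $H_k$ is a martingale up to time $\tau$, plus the time integral of
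\begin{equation}\label{Hk}
2\,\Gamma(k''*\mu)+k(0)\,\mu(c^N)-\frac{2\nu_N}Nk''(0)|\mu| .
\end{equation}
The second term comes from branching. The third appears because the diagonal terms of $H_k$ do not feel the Brownian motion.

We introduce an intermediate scale $\ell$ by
\[
\gamma=\Big(\frac\eps{\nu_N}+\frac1{N\eps}\Big)^{1/4},\qquad\ell=\frac\eps\gamma .
\]
Then $\gamma\to0$ and $\ell\le C\eps^{3/4}\to0$. We take $N$ so large that $\gamma\le1$ and $\hat V(\eps\xi)\ge1/2$ for $|\xi|\le2/\ell$. Fix an even Schwartz probability density $\zeta$ with $\supp\hat\zeta\subset[-1,1]$, and set
\begin{gather*}
w=\zeta_\ell*\mu,\qquad P=\zeta_\ell*\Pi\ge0,\qquad\cE=\iint g_\eps(x-y)\mu(dx)\mu(dy),\\
\cI=-\mu\big((V_\eps)''*\mu\big)=\frac1{2\pi}\int\xi^2\hat V(\eps\xi)|\hat\mu(\xi)|^2d\xi .
\end{gather*}
Let $\|f\|_{1,\eps}^2=\|f\|_2^2+\eps^2\|f'\|_2^2$. The dual norm of $\mu$ is $\cE^{1/2}$, and $|f|$ has the same norm as $f$. Hence
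\begin{equation}\label{dual}
\mu(|f|)\le\cE^{1/2}\|f\|_{1,\eps}.
\end{equation}

The first lemma is deterministic. It identifies the pressure on the scale $\ell$.

\begin{lemma}\label{lem_one}
For $Q\in\{V,K\}$ and every configuration,
\begin{gather}
\|Q_\eps*\mu-w\|_{1,\eps}^2\le C\ell^2\cI,\qquad\cE\le C\big(\|w\|_2^2+\ell^2\cI\big),\label{one1}\\
\|P-\tfrac12w^2\|_1\le C\big(\gamma\|w\|_2^2+\gamma^{-1}\ell^2\cI\big).\label{one2}
\end{gather}
\end{lemma}

\begin{proof}
i) A non-negative function $f$ on $\R$ with bounded second derivative satisfies $(f')^2\le2\|f''\|_\infty f$. Applied to $f=(1+\xi^2)^2\hat V$, this gives $(1+\xi^2)^2(\hat V')^2\le C\hat V$. Since $\hat K=\hat V+\xi\hat V'$, we get $(1+\xi^2)\hat Q^2\le C\hat V$ for both kernels. It follows that
\[
(1+\eps^2\xi^2)\big|\hat Q(\eps\xi)-\hat\zeta(\ell\xi)\big|^2\le C\ell^2\xi^2\hat V(\eps\xi).
\]
Indeed, for $|\xi|>1/\ell$ we have $\hat\zeta(\ell\xi)=0$. For $|\xi|\le1/\ell$, both transforms equal $1+O(\ell|\xi|)$ and $\hat V(\eps\xi)\ge1/2$. This proves the first estimate.

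ii) Choose $r>0$ such that $V$ is bounded below by a positive constant on $[-r,r]$. Partition $\R$ into consecutive intervals of length $r\eps$, with masses $a_j$. Then
\[
\cE\le\frac C\eps\sum_{i,j}e^{-r|i-j|}a_ia_j\le\frac C\eps\sum_ja_j^2\le CH_{V_\eps}=\frac C{2\pi}\int\hat V(\eps\xi)|\hat\mu|^2d\xi .
\]
The frequencies with $\hat\zeta(\ell\xi)\ge1/2$ contribute at most $C\|w\|_2^2$. At the other frequencies $\ell|\xi|$ is bounded below, so they contribute at most $C\ell^2\cI$.

iii) Let $\|\psi_0\|_\infty\le1$ and $\psi=\zeta_\ell*\psi_0$. Then $|\psi|\le1$, $|\psi'|\le C/\ell$, and $(P,\psi_0)=\Pi(\psi)$. We make four replacements:
\begin{align*}
|2\Pi(\psi)-\mu(\psi\,K_\eps*\mu)|&\le C\gamma\,\cE,&
|\mu(\psi\,K_\eps*\mu)-\mu(\psi w)|&\le C\ell\,\cI^{1/2}\cE^{1/2},\\
|\mu(\psi w)-(\psi,w^2)|&\le C\ell\,\cI^{1/2}\|w\|_2,&
|(\psi-\psi_0,w^2)|&\le C\ell\,\cI^{1/2}\|w\|_2 .
\end{align*}
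The first holds because $K_\eps\le Cg_\eps$ and $K_\eps$ is supported in an interval of length $C\eps$. The second follows from \eqref{dual} and \eqref{one1}. For the third we use Parseval's identity: the spectrum of $\psi w$ lies in $|\xi|\le2/\ell$, and there $|1-\hat\zeta(\ell\xi)|^2\le C\ell^2\xi^2\hat V(\eps\xi)$. The fourth follows from
\[
\|\zeta_\ell*w^2-w^2\|_1\le C\ell\|w\|_2\|w'\|_2,\qquad\|w'\|_2^2\le C\cI .
\]
Adding the four bounds and using \eqref{one1} and Young's inequality, we obtain \eqref{one2}.
\end{proof}

The next two estimates use the dynamics.

\begin{lemma}\label{lem_two}
We have
\begin{equation}\label{two}
\E_\tau[\ell^2\cI]\le C|\mu_0|\gamma^2,\qquad\E_\tau\big[(P,w-g_\lambda*w)\big]\le C|\mu_0|(\lambda+\gamma).
\end{equation}
\end{lemma}

\begin{proof}
First take $k=V_\eps$ in \eqref{Hk}. Then $H_k\ge0$ and $H_k(0)\le CA|\mu_0|/\eps$. Moreover $\Pi(k''*\mu)=-\mu(|k'*\mu|^2)\le0$. Therefore
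\[
2\nu_N\E_\tau[\cI]\le C|\mu_0|\Big(\frac1\eps+\frac{\nu_N}{N\eps^3}\Big),
\]
which is the first estimate.

Next take $k=\lambda^2g_\lambda*\zeta_\ell*\zeta_\ell$. Then $0\le k\le\lambda/2$ and $-k''(0)\le C/\ell$. Since $k''*\mu=\zeta_\ell*(g_\lambda*w-w)$, we have
\[
\Gamma(k''*\mu)=-(P+\nu_Nw,\,w-g_\lambda*w)\le-(P,w-g_\lambda*w).
\]
The second estimate follows from \eqref{Hk} and $1/(N\ell)\le\gamma$.
\end{proof}

The error in \eqref{one2} is controlled only in $L^1$, so it cannot be tested against $w$. We test it against a truncation of $w$ instead.

\begin{lemma}\label{lem_apriori}
Let $v=w\wedge\gamma^{-1/2}$. For all large $N$,
\begin{gather}
\E_\tau\big[\|w\|_2^2+\|v\|_3^3\big]\le C|\mu_0|,\qquad\E_\tau\big[\|P-\tfrac12w^2\|_1\big]\le C|\mu_0|\gamma,\label{ap1}\\
\E_\tau\big[\|P-\tfrac12v^2\|_1+\|w-v\|_1+\|w-v\|_2^2\big]\le C|\mu_0|\gamma^{1/2}.\label{ap2}
\end{gather}
Furthermore, $\limsup_N\E_\tau[\|w-g_\lambda*w\|_2^2]\le C\lambda^{1/2}$.
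\end{lemma}

\begin{proof}
i) Put $E_2=\E_\tau[\|w\|_2^2]<\infty$ and $D=\E_\tau[\|P-\frac12w^2\|_1]$. By \eqref{one2} and \eqref{two},
\[
D\le C\gamma(E_2+|\mu_0|).
\]
Since $P\ge0$, for every $\Lambda>0$ we have
\begin{equation}\label{trunc}
(P,w)\ge(P,w\wedge\Lambda)\ge\tfrac12(w^2,w\wedge\Lambda)-\Lambda\|P-\tfrac12w^2\|_1 .
\end{equation}
We use \eqref{two} with $\lambda=1$. As $g*w\le A/2$ before $\tau$, this yields
\[
\E_\tau[(w^2,w\wedge\Lambda)]\le C|\mu_0|+\tfrac A2E_2+(A+2\Lambda)D .
\]
Take $\Lambda=A$ and note that $w^2(w\wedge A)\ge Aw^2-A^2w$. For small $\gamma$ we obtain $E_2\le C|\mu_0|$, and hence $D\le C\gamma|\mu_0|$.

Now take $\Lambda=\gamma^{-1/2}$. This gives $\E_\tau[(w^2,v)]\le C|\mu_0|$, which proves \eqref{ap1}. It also gives $\E_\tau[\|w^2\one_{\{w>\Lambda\}}\|_1]\le C|\mu_0|\gamma^{1/2}$, which proves \eqref{ap2}.

ii) Fix $\lambda$. By \eqref{trunc} and $g_\lambda*w\le A/(2\lambda)$,
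\begin{align*}
\tfrac12(v^2,v-g_\lambda*v)&\le(P,w-g_\lambda*w)+\gamma^{-1/2}\|P-\tfrac12w^2\|_1\\
&\quad+\frac A{2\lambda}\|P-\tfrac12v^2\|_1+\tfrac12\|v\|_3^2\|g_\lambda\|_3\|w-v\|_1 .
\end{align*}
Under $\E_\tau$, the last three terms tend to zero as $N\to\infty$. This follows from \eqref{ap1}, \eqref{ap2}, H\"older's inequality and $\|w-v\|_1\le A$. On the other hand, by symmetry and Jensen's inequality,
\[
(v^2,v-g_\lambda*v)=\frac12\iint g_\lambda(x-y)\big(v(x)^2-v(y)^2\big)\big(v(x)-v(y)\big)\,dx\,dy\ge\frac12\|v-g_\lambda*v\|_3^3 .
\]
So \eqref{two} implies $\limsup_N\E_\tau[\|v-g_\lambda*v\|_3^3]\le C\lambda$. We conclude with \eqref{ap2} and the inequality $\|f\|_2^2\le\|f\|_1^{1/2}\|f\|_3^{3/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_repl} for (D)]
Fix $\lambda$. As $N\to\infty$, we have $g_\lambda*w-u^\lambda\to0$ in $L^1\cap L^\infty$, uniformly over $|\mu|\le A$. Since
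\[
\|g_\lambda*w\|_3\le\|v\|_3+\|g_\lambda\|_3\|w-v\|_1,
\]
Lemma~\ref{lem_apriori} gives \eqref{H1}. It also gives $\limsup_N\E_\tau[\|w-u^\lambda\|_2^2]\le C\lambda^{1/2}$. The first term in \eqref{H2} is therefore controlled by \eqref{ap1} and
\begin{align*}
d(\Gamma,\alpha(u^\lambda))&\le C\ell\|P\|_1+\|P-\tfrac12w^2\|_1+\|w-u^\lambda\|_2\big(\|w\|_2+\|u^\lambda\|_2\big)\\
&\quad+C\big(|\nu_N-\nu|+\lambda\big).
\end{align*}
For the second term, note that $\|f\|_{1,\eps}\le2\|f\|_2$ if the spectrum of $f$ lies in $|\xi|\le1/\ell$. By \eqref{dual} and \eqref{one1},
\[
\mu(|V_\eps*\mu-u^\lambda|)\le C\cE^{1/2}\big(\ell\,\cI^{1/2}+\|w-g_\lambda*w\|_2\big)+A\|g_\lambda*w-u^\lambda\|_\infty .
\]
Since $\E_\tau[\cE]\le C$ and $c$ is Lipschitz, \eqref{H2} follows.
\end{proof}

\subsection{A priori estimates for the lattice scheme}
Here the pressure is an explicit function of the local density, so only the large-scale estimate is needed.

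\begin{proof}[Proof of Proposition~\ref{prop_repl} for (L)]
We regard $w$ as the step function with value $w_j$ on the cell of length $h$ centred at $jh$. Then $|\Gamma|=\|w\|_m^m$. Let $k=\lambda^2g_\lambda$, and let $\Delta_h$ be the second difference quotient. A direct computation gives
\[
\Delta_hk(jh)=\frac ah\big(p_j-\one_{\{j=0\}}\big),\qquad a=\frac\lambda h\sinh\frac h\lambda\ge1,\qquad p_j=\tanh\Big(\frac h{2\lambda}\Big)e^{-|j|h/\lambda},
\]
and $\sum_jp_j=1$. Write $(p*w)_j=\sum_ip_{j-i}w_i$.

A jump from $x$ to a neighbour $y$ changes $H_k$ by
\[
\frac2N\big(k*\mu(y)-k*\mu(x)\big)+\frac2{N^2}\big(k(0)-k(h)\big).
\]
The total jump rate is $2Nh^{-2}\|w\|_m^m$, and $k(0)-k(h)\le h/2$. Hence the drift of $H_k$ is at most
\[
-2a\,(w^m,w-p*w)+\frac2{Nh}\|w\|_m^m+\frac\lambda2\mu(c^N).
\]
As in Lemma~\ref{lem_apriori}, $2(w^m,w-p*w)\ge\|w-p*w\|_{m+1}^{m+1}$. We conclude that
\[
\E_\tau\big[\|w-p*w\|_{m+1}^{m+1}\big]\le2\E_\tau\big[(w^m,w-p*w)\big]\le C\lambda+\frac2{Nh}\E_\tau[\|w\|_m^m].
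\]
For $\lambda=1$ we have $p*w\le A/2$. Young's inequality, in the form $w^m\le\delta w^{m+1}+C_\delta w$, then gives $\E_\tau[\|w\|_{m+1}^{m+1}]\le C$.

For fixed $\lambda$, we have $p*w-u^\lambda\to0$ in $L^1\cap L^\infty$, uniformly over $|\mu|\le A$. Thus
\[
\limsup_N\E_\tau\big[\|w-u^\lambda\|_{m+1}^{m+1}\big]\le C\lambda,
\]
and \eqref{H1} follows. Finally,
\begin{align*}
d(\Gamma,(u^\lambda)^m)&\le h\|w\|_m^m+C\|w-u^\lambda\|_m\big(\|w\|_m+\|u^\lambda\|_m\big)^{m-1},\\
\mu(|w-u^\lambda|)&\le\|w\|_{(m+1)/m}\|w-u^\lambda\|_{m+1}+A^2h/\lambda^2 .
\end{align*}
Interpolation between $L^1$ and $L^{m+1}$ gives \eqref{H2}.
\end{proof}

\section{Convergence of the particle approximations}\label{sec_conv}

\begin{theorem}[Existence and convergence]\label{thm_conv}
Consider system (L) with $m>1$, or system (D) under Assumption~\ref{assD}. Suppose that $\mu_0^N\to\mu_0$ in $\M$.
\begin{enumerate}[i)]
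\item The processes $\mu^N$ are tight in $D([0,\infty);\M)$. Every limit point is a solution of \eqref{spme}--\eqref{br} with initial datum $\mu_0$, and almost surely $u\in L^{m+1}((0,T)\times\R)$ for all $T$.
\item If $c$ is a positive constant, then $\mu^N$ converges in law to the unique solution.
\end{enumerate}
In particular, the martingale problem for $du=\partial_x^2u^m\,dt+\sqrt u\,dW$ is well posed for all $m>1$ and $\mu_0\in\M$, and the rescaled system \eqref{fixed} converges to \eqref{limit}.
\end{theorem}

\begin{proof}
Since $\PP(\tau_A\le T)\le|\mu_0^N|/A$, it suffices to establish convergence in probability and tightness up to time $\tau$, for each large $A$.

\emph{Step 1: tightness.} Before $\tau$ we have $\|\alpha(u^\lambda)\|_1\le C_\lambda$. Hence, for $s\le t\le\tau$,
\[
\int_s^t|\Gamma^N_r|\,dr\le C_\lambda(t-s)+\int_0^\tau d\big(\Gamma^N_r,\alpha(u^\lambda_r)\big)\,dr .
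\]
By \eqref{H2}, the processes $\int_0^\cdot|\Gamma^N|\,dr$ are $C$-tight, and $\E_\tau[|\Gamma^N|]\le C$ for large $N$. For $\phi\in C_b^2$, the drift in \eqref{mart} and the bracket in \eqref{bracket} are therefore $C$-tight. The jumps tend to zero, so $\mu^N(\phi)$ is $C$-tight by \cite[Theorem VI.4.13]{JS}.

Let $\chi$ be smooth with values in $[0,1]$, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Put $\chi^R=\chi(\cdot/R)$. By \eqref{mart} and Doob's inequality,
\[
\PP\Big(\sup_{t\le\tau}\mu^N_t(\chi^R)>\delta\Big)\le\delta^{-1}\big(\mu_0^N(\chi^R)+CR^{-2}\big).
\]
This gives compact containment. Tightness follows from Jakubowski's criterion \cite{J}, and every limit point $\mu$ is continuous.

\emph{Step 2: the density.} By \eqref{H1} and lower semicontinuity,
\[
\E\Big[\one_{\{\sup_{t\le T}|\mu_t|<A\}}\int_0^T\|g_\lambda*\mu_t\|_{m+1}^{m+1}dt\Big]\le C,
\]
uniformly in $\lambda$. By Fatou's lemma, $g_\lambda*\mu$ is almost surely bounded in $L^{m+1}((0,T)\times\R)$ along some sequence $\lambda\to0$. So $\mu_t$ has a density $u$ in this space, and we may take $u=\liminf_{n}g_{1/n}*\mu$, which is progressively measurable. Moreover $g_\lambda*u\to u$ in $L^1\cap L^{m+1}$ of $(0,T)\times\R$.

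\emph{Step 3: the martingale problem.} For $\phi\in C_c^\infty$, consider the functionals
\[
\int_0^t\big(\alpha(g_\lambda*\mu_s),\phi''\big)\,ds,\qquad\int_0^t\mu_s\big(\phi^2c(g_\lambda*\mu_s)\big)\,ds .
\]
They depend continuously on the path. Evaluated at $\mu^N$, they approximate the drift in \eqref{mart} and the bracket of $M^N(\phi)$. By \eqref{H2} and \eqref{bracket}, the error tends to zero in probability, uniformly on $[0,T]$, as first $N\to\infty$ and then $\lambda\to0$. Evaluated at $\mu$, they converge as $\lambda\to0$ to
\[
\int_0^t(\alpha(u),\phi'')\,ds\qquad\text{and}\qquad G_t=\int_0^t(u\,c(u),\phi^2)\,ds,
\]
by Step 2. Hence $(\mu^N,M^N(\phi),\langle M^N(\phi)\rangle)$ converges in law to $(\mu,M(\phi),G)$ along the subsequence.

Stop these processes when $|M^N(\phi)|+\langle M^N(\phi)\rangle$ reaches a given level. For all but countably many levels the stopped processes converge as well, and they are uniformly bounded. So $M(\phi)$ and $M(\phi)^2-G$ are local martingales in the filtration of $\mu$. This proves i).

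Part ii) follows from i) and Theorem~\ref{thm_unique}. The last assertion follows from Example~\ref{ex_scaling} and the fact that every $\mu_0\in\M$ is a limit of lattice configurations.
\end{proof}

\begin{rem}\label{rem_noBM}
The theorem fails for (D) with $\nu_N=0$, $c=1$ and $\mu_0\ne0$. In that case all descendants of an initial particle occupy the same position. A family survives until time $t$ with probability $2/(2+Nt)$, so the expected number of occupied positions is at most $2|\mu_0^N|/t$. Every limit of $\mu_t^N$ is therefore purely atomic. For smooth $V$, the formal derivation in \cite{DGG} thus needs a mechanism that separates offspring, even though this mechanism is invisible in \eqref{limit}.
\end{rem}

\section{Finite speed of propagation}\label{sec_fsp}

In this section $\sigma$ is any field allowed by Definition~\ref{def_sol}. The key point is that a small non-negative mass cannot have a large quadratic variation. This bounds the noise term in Lemma~\ref{lem_energy} without any information on $\sigma$.

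\begin{theorem}[Finite speed of propagation]\label{thm_fsp}
Let $\alpha(z)=\kappa z^m$ with $\kappa>0$ and $m>1$. Let $\mu$ be any solution of \eqref{spme} with $\supp\mu_0\subset[x_-,x_+]$. Then, for all $R,T>0$,
\[
\PP\big(\supp\mu_t\not\subset[x_--R,x_++R]\text{ for some }t\le T\big)\le C_m|\mu_0|\Big(\frac{\kappa T}{R^{m+1}}\Big)^{1/(m-1)},
\]
where $C_m$ depends only on $m$.
\end{theorem}

\begin{proof}
By symmetry we consider only the left edge. The class of solutions is invariant under scaling, because $\sigma$ is arbitrary. Specifically,
\[
(\kappa T/R^2)^{1/(m-1)}\,u\big(Tt,\,x_-+R(x-1)\big)
\]
is a solution with $\kappa=1$ and initial mass $|\mu_0|(\kappa T/R^{m+1})^{1/(m-1)}$. So we may assume that $\kappa=1$, $\supp\mu_0\subset[1,\infty)$ and $|\mu_0|<1$. We must show that $\mu$ charges $(-\infty,0)$ during $[0,1]$ with probability at most $C|\mu_0|$. In this proof, $C$ depends only on $m$.

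Let $r_n=4^{-n}$. Choose smooth $\phi_n$ with values in $[0,1]$ such that $\phi_n=1$ on $(-\infty,r_n/2]$, $\phi_n=0$ on $[r_n,\infty)$, and $|\phi_n''|\le C16^n$. Put
\[
Z_n(t)=\mu_t(\phi_n),\qquad J_n(t)=\int_0^t\!\!\int_{-1}^{r_n}u^m,\qquad J_\infty(t)=\int_0^t\!\!\int_{-1}^{0}u^m .
\]
Let $\theta=(m-1)/m$, $\Lambda=16^{1/\theta}$ and $b_n=b\Lambda^{-n}$, with $b>0$ to be chosen. Fix $k\in\mathbb N$ and a localizing time $\tau'$. Define
\[
\tau=1\wedge\tau'\wedge\inf\{t:\ |\mu_t|\ge1\text{ or }Z_n(t)\ge b_n\text{ for some }n\le k\},\qquad e_n=\E J_n(\tau).
\]

\emph{Step 1: $e_0\le C|\mu_0|$.} The total mass is a martingale bounded by one up to time $\tau$. Hence $\E\langle M(1)\rangle_\tau\le|\mu_0|$. Lemma~\ref{lem_energy} with $\omega=e^{-|x|}$ gives
\[
\E\int_0^\tau\!\!\int\omega u^{m+1}\le2|\mu_0|+\E\int_0^\tau\!\!\int\omega u^m<\infty .
\]
The claim follows from $u^m\le\frac12u^{m+1}+Cu$.

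\emph{Step 2: the iteration.} Let $n\le k$. We have $Z_n(0)=0$, and the drift of $Z_n$ has total variation at most $C16^nJ_n$. Also $0\le Z_n\le b_n$ up to time $\tau$. Taking expectations of $Z_n$ and of $Z_n^2$, we find
\begin{equation}\label{Zn}
\sup_t\E Z_n(t\wedge\tau)\le C16^ne_n,\qquad\E\langle M(\phi_n)\rangle_\tau\le C16^nb_ne_n .
\end{equation}
Let $\omega$ be the piecewise linear weight that equals one on $[-1,r_{n+1}]$ and vanishes outside $[-2,r_n/2]$. On its support we have
\[
F_0=0,\qquad F\le Z_n\le b_n,\qquad\int_{-\infty}^x\sigma^2\,dy\le(\sigma^2,\phi_n^2).
\]
In Lemma~\ref{lem_energy}, the contribution of $[-2,-1]$ to the term with $\omega'$ is non-positive. Hence
\[
\E\int_0^\tau\!\!\int_{-1}^{r_{n+1}}u^{m+1}\le C4^nb_ne_n+C\,\E\langle M(\phi_n)\rangle_\tau\le C16^nb_ne_n .
\]
By \eqref{Zn}, we also have $\E\int_0^\tau\int_{-1}^{r_{n+1}}u\le C16^ne_n$. Since $u^m=(u^{m+1})^\theta u^{1-\theta}$, H\"older's inequality yields
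\[
e_{n+1}\le C_*16^nb_n^\theta e_n=C_*b^\theta e_n .
\]
Choose $b$ so that $C_*b^\theta=1/(32\Lambda)$. Then $e_n\le C(32\Lambda)^{-n}|\mu_0|$ for $n\le k+1$.

\emph{Step 3: conclusion.} By \eqref{Zn} and Markov's inequality,
\[
\PP(\tau<1)\le\PP(\tau'<1)+|\mu_0|+\sum_{n\le k}C16^n\frac{e_n}{b_n}\le\PP(\tau'<1)+C|\mu_0| .
\]
For $\delta>0$ we have $\PP(J_\infty(1)>\delta)\le\PP(\tau<1)+e_{k+1}/\delta$. Letting $\tau'\uparrow\infty$, then $k\to\infty$, and then $\delta\to0$, we get
\[
\PP(J_\infty(1)>0)\le C|\mu_0| .
\]
Finally, take $\phi\in C_b^2$ positive on $(-\infty,0)$, constant on $(-\infty,-1]$, and zero on $[0,\infty)$. Until $J_\infty$ becomes positive, $\mu_t(\phi)$ is a non-negative local martingale starting at zero, so it vanishes. Thus, on the event $\{J_\infty(1)=0\}$, we have $\mu_t((-\infty,0))=0$ for all $t\le1$.
\end{proof}

\begin{rem}
The support is almost surely bounded on bounded time intervals, and it does not jump outwards at $t=0$. The scale $R\sim(\kappa|\mu_0|^{m-1}T)^{1/(m+1)}$ is that of the Barenblatt solution, so it cannot be improved. The theorem applies to $m=2$ and $\sigma=u$, which is the whole-line version of the equation simulated with white noise in \cite{BGV}.
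\end{rem}

\section{The descendants of a single particle}\label{sec_yaglom}

We now combine the three preceding theorems.

\begin{theorem}[Conditional limit profile]\label{thm_yaglom}
Let $V$ satisfy Assumption~\ref{assD}~i), and start the system \eqref{fixed} from one particle at the origin. Conditionally on survival until time $t$, the measure
\[
\frac1t\sum_i\delta_{t^{-2/3}Y^i(t)}
\]
converges in law in $\M$, as $t\to\infty$, to a random density $U\in L^1\cap L^3(\R)$. The law of $U$ does not depend on $V$. Its mass is exponentially distributed with mean $1/2$, and
\[
\PP(\supp U\not\subset[-R,R])\le CR^{-3}.
\]
\end{theorem}

\begin{proof}
We use the scaling of Example~\ref{ex_scaling} with $\mu_0^N=N^{-1}\delta_0$. Let $\cY^N_s$ be the law of $\mu^N_s$ given $\mu_s^N\ne0$. We must show that $\cY_1^N$ converges.

The number of particles is a critical linear birth and death process. Hence $\PP(\mu^N_s\ne0)=2/(2+Ns)$, and under $\cY^N_s$ the mass converges in law to $s\mathbf e/2$, where $\mathbf e$ is a standard exponential variable.

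Let $S_t^N$ be the transition operators of the particle system, and $S_t$ those of \eqref{limit}. By Theorem~\ref{thm_conv}, we have $S^N_tf(\mu^N)\to S_tf(\mu)$ whenever $\mu^N\to\mu$ and $f$ is bounded and continuous. In particular, $S_tf$ is continuous.

\emph{Step 1: a moment bound.} The estimates of Lemma~\ref{lem_apriori} are linear in the initial mass, which is $1/N$ here. We use \eqref{mart} with $\phi=x^2$, which is admissible before $\tau$, together with $|\Pi|=\|P\|_1$ and $\|v\|_2^2\le|\mu|^{1/2}\|v\|_3^{3/2}$. For $s\le T$ this gives
\begin{equation}\label{mom}
N\,\E\mu^N_{s\wedge\tau}(x^2)=2N\,\E\int_0^{s\wedge\tau}|\Gamma^N_r|\,dr\le C\big(s^{1/2}+\gamma^{1/2}+\nu_N\big).
\end{equation}
Since $N\,\PP(\tau_A\le s)\le1/A$, the family $(\cY^N_s)_N$ is tight for each $s>0$.

\emph{Step 2: identification of the limit.} Let $f$ be bounded and $1$-Lipschitz on $\M$, with $f(0)=0$. Let $\cY$ be a limit point of $\cY_1^N$, and fix $s\in(0,1)$. Along a further subsequence, $\cY^N_s$ converges to some $\cY'$. The Markov property at time $s$ gives
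\[
\cY(f)=s^{-1}\cY'(S_{1-s}f).
\]
By the contraction \eqref{contr},
\[
\big|S_{1-s}f(\mu)-S_{1-s}f(|\mu|\delta_0)\big|\le q(\mu):=\min\{\mu(|x|),\,2\|f\|_\infty\}.
\]
The function $q$ is lower semicontinuous. We take $A=1$ in \eqref{mom} and apply the Cauchy--Schwarz inequality. We also use $\PP(\tau_1\le s)\le\E|\mu^N_s|^2=N^{-2}+s/N$. This yields
\[
\frac2s\,\cY'(q)\le\limsup_NN\,\E q(\mu_s^N)\le Cs^{1/4}+2\|f\|_\infty s .
\]
Consequently,
\begin{equation}\label{formula}
\cY(f)=\lim_{s\to0}\frac1s\,\E\,S_{1-s}f\big(\tfrac s2\mathbf e\,\delta_0\big).
\end{equation}
The right-hand side depends neither on the subsequence nor on $V$. Functions $f$ of this kind determine probability measures on $\M$. So $\cY^N_1\to\cY$.

\emph{Step 3: properties of the limit.} Formula \eqref{formula} extends by linearity to all bounded Lipschitz $f$ with $f(0)=0$. Apply it to $f(\mu)=\min\{1,j\mu(\psi)\}$, where $\psi=\min\{1,\operatorname{dist}(\cdot,[-R,R])\}$. Theorem~\ref{thm_fsp} with $m=2$ gives $\cY(f)\le CR^{-3}$. Letting $j\to\infty$ proves the bound on the support.

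By definition, $\cY^N_s$ is the image of $\cY_1^{Ns}$ under the map that multiplies mass by $s$ and dilates space by $s^{2/3}$. Hence $\cY^N_s$ converges to the corresponding image $\cY_s$ of $\cY$. The Markov property at time one shows that
\[
(1+r)^{-1}\cY_{1+r}=\cY S_r\qquad\text{on }\M\setminus\{0\}.
\]
By Theorem~\ref{thm_conv} and Fubini's theorem, for a.e.\ $r$ the right-hand side is carried by densities in $L^3(\R)$. By scaling, so is $\cY$.
\end{proof}

\end{document}
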